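\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}

\title{Improved Bounds for $k$ Shortest Simple Paths in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of finding the $k$ shortest simple paths between two vertices of an undirected graph with $n$ vertices, $m$ edges and non-negative integer edge lengths. If vertices may repeat, Eppstein's algorithm produces an implicit representation of the $k$ best solutions in $O(m+n\log n+k)$ time. For simple paths, the $O(k(m+n\log n))$ time algorithm of Katoh, Ibaraki and Mine (1982) spends a full shortest path computation on each path.

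We give a Las Vegas algorithm with expected running time $\Ot(m+k\sqrt{\min(k,m)})$. It returns the $k$ lengths and a structure that reports any of the paths in time linear in its number of edges. To the best of our knowledge, this is the first algorithm for general undirected graphs that takes sublinear time per path. It runs in near-linear time whenever $k\le m^{2/3}$, and it spends $\Ot(\sqrt n)$ time per path on sparse graphs.
\end{abstract}

\section{Introduction}
Ranking the paths between two vertices by length is a classical problem, and its difficulty depends on whether a path may visit a vertex twice. If it may, Eppstein \cite{Epp} finds the $k$ shortest paths in $O(m+n\log n+k)$ time. Since the paths can have $\Theta(kn)$ edges in total, his algorithm outputs their lengths together with an implicit representation, from which each path can be read off on demand.

Much less is known for \emph{simple} paths. The algorithms of Yen \cite{Yen} and Lawler \cite{Law} take $O(kn(m+n\log n))$ time. In directed graphs, even the case $k=2$ is subcubic-equivalent to all-pairs shortest paths \cite{VW}. In undirected graphs, Katoh, Ibaraki and Mine \cite{KIM} achieved $O(k(m+n\log n))$ time, and we know of no published polynomial improvement. Sublinear time per path is known for restricted classes: Eppstein and Kurz \cite{EK} obtain $O(n+k\log n)$ time for graphs of bounded treewidth. The related listing algorithms of \cite{BFG,RSS} write the paths out explicitly, and the first of them does not rank them.

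We show that the linear cost per path can be avoided in every undirected graph. Throughout, $W$ bounds the edge lengths, and $\Ot(\cdot)$ hides factors polylogarithmic in $n$, $k$ and $W$.

\begin{theorem}\label{t:main}
Let $G$ be a connected undirected graph with $m$ edges and lengths in $\{0,\dots,W\}$, and let $s\ne t$ be two vertices. A Las Vegas algorithm finds the $k$ shortest simple $s$--$t$ paths (all of them, if there are fewer) in expected time
\[
\Ot\bigl(m+k\sqrt{\min(k,m)}\bigr).
\]
It returns their lengths in sorted order and a structure that lists any one of the paths in time linear in its number of edges.
\end{theorem}

The algorithm is randomized, requires integer lengths, and does not reach the $\Ot(m+k)$ bound known for non-simple paths.

\paragraph{Overview of the Result}
We search for a threshold $\theta$ and enumerate the simple paths of length at most $\theta$. The disjoint paths algorithm of Suurballe and Tarjan \cite{ST} identifies the edges on such paths in near-linear time. We prove that if there are $c$ such paths, then their union has $O(c)$ edges once vertices of degree two are suppressed.

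Following Lawler \cite{Law}, we take one path, the \emph{spine}, and group the others by the place where they leave it. Each group is a smaller instance of the same problem. Shrinking the graph separately for each group would take quadratic time.

We therefore treat a whole block of spine edges at once. The main structural result is that, for a suitably chosen block, all short paths leaving it are covered by three subgraphs. Each is obtained by forbidding one direction of one edge. If $c$ paths leave the block, these subgraphs cross only $O(c^2)$ times. Hence we can bisect blocks on graphs that shrink quickly. A random choice of the spine lets us charge the work to paths outside the largest group.

\paragraph{Model of Computation}
We use the word-RAM with words of $\Omega(\log(nkW))$ bits and a source of random bits.

\paragraph{Outline of the Paper}
Section~\ref{s:pre} fixes the notation. Section~\ref{s:union} bounds the size of unions of short paths, and Section~\ref{s:cover} proves the covering result. Section~\ref{s:split} uses it to split an instance along a spine. We prove Theorem~\ref{t:main} in Section~\ref{s:alg} and list some consequences in Section~\ref{s:impl}.

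\section{Preliminaries}\label{s:pre}
\subsection{Instances and Routes}
An \emph{instance} consists of an undirected multigraph $H$ with positive integer edge lengths, distinct \emph{terminals} $x,x'$, and an integer budget $\theta$. Its \emph{size} is the number of edges. A \emph{route} is a simple $x$--$x'$ path, and it is \emph{short} if its length is at most $\theta$. We write $|P|$ for the length or cost of $P$, and $P[u,v]$ for its part between $u$ and $v$. For an edge $e$, let $\omega(e)$ be the length of a shortest route through $e$.

To \emph{suppress} a vertex of degree two is to merge its two edges into one. Terminals, and vertices that we declare \emph{kept}, are never suppressed. To \emph{reduce} an instance, we delete all edges with $\omega(e)>\theta$ and all isolated vertices, and suppress as many vertices as possible. This preserves the short routes.

\subsection{Flows}
The \emph{network} of $H$ has two nodes $v^-,v^+$ for each vertex $v$, joined by an arc $v^-v^+$ of cost $0$. An edge $uv$ gives arcs $u^+v^-$ and $v^+u^-$, whose cost is its length. All capacities are $1$. Our flows are integral and send one unit from each of $x^-$ and $x'^-$.

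Orienting a route towards one of its edges $e=uv$ gives a flow to $u^+$ and $v^+$. Conversely, any flow to these nodes consists of two vertex-disjoint paths and possibly some cycles. The two paths form a route together with $e$.

In the residual network of a flow, each used arc is replaced by its \emph{reversed arc}, with negated cost. If the flow ends at two nodes $u^+,v^+$, then every node $w^-$ has at most one leaving arc and every node $w^+$ has at most one entering arc. A \emph{potential} is a function $\pi$ with $\pi(b)\le\pi(a)+\text{cost}(ab)$ for all residual arcs $ab$. In particular, a potential does not decrease along the flow.

\begin{fact}[see \cite{AMO}]\label{f:flow}
A flow has minimum cost among the flows with the same sinks if and only if its residual network has no negative cycle, if and only if that network has a potential. The difference of two flows decomposes into arc-disjoint residual cycles and paths from the old sinks to the new ones. In the absence of negative cycles, a closed walk through an arc contains a cycle through that arc of no larger cost.
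\end{fact}

Let $h=(p,y)$ be an edge oriented from $p$ to $y$. A route \emph{serves} one of its edges or vertices if the route, oriented towards that edge or vertex, does not use the arc $p^+y^-$. Thus a route avoiding $h$ serves all its edges. A route containing $h$ serves $h$ and the edges on the side of $p$. Let $U(h)$ be the subgraph formed by $h$ and all edges served by short routes.

\subsection{Algorithmic Prerequisites}
\begin{theorem}[Suurballe and Tarjan \cite{ST}]
Given a digraph with $\mu$ arcs of non-negative cost and a source $o$, one can compute in $O(\mu\log\mu)$ time, for all nodes $v$, the minimum total cost of two arc-disjoint paths from $o$ to $v$.
\end{theorem}

Add to the network a source with arcs to $x^-$ and $x'^-$. For each edge $uv$, add a node with arcs from $u^+$ and $v^+$. The theorem then yields all values $\omega(e)$. Deleting the arc $p^+y^-$ first yields $U(h)$. So reducing an instance and computing $U(h)$ both take near-linear time, as does finding a minimum-cost flow for one pair of sinks.

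\section{Unions of Short Routes}\label{s:union}
In the next lemma $h$ is a fixed oriented edge. We also allow $h$ to be absent, in which case a route serves everything on it.

\begin{lemma}\label{l:between}
Let $e,e'\neq h$ be distinct edges, and let $P$ be both a shortest route serving $e$ and a shortest route serving $e'$. If a vertex $w$ lies on $P$ between $e$ and $e'$, then no route shorter than $P$ serves $w$.
\end{lemma}
\begin{proof}
Subdivide $e$ and $e'$ by vertices $r$ and $r'$, where $r$ is the one closer to $x$ on $P$. Delete the arc of $h$. For $z\in\{r,w,r'\}$, view $P$ as a flow of two units into $z^-$ in the network without the arc $z^-z^+$, and let $N_z$ be its residual network. No arc of $N_z$ enters $z^+$.

By assumption, $N_r$ and $N_{r'}$ have potentials $\pi$ and $\pi'$. Shift them so that $\pi(w^-)=\pi'(w^-)$. We may take $\pi(r^+)$ and $\pi'(r'^+)$ arbitrarily large.

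Call the nodes of the vertices of $P[r,w]-w$ \emph{left}, and those of $P[w,r']-w$ \emph{right}. Potentials do not decrease along the flow. Hence $\pi'\le\pi(w^-)\le\pi$ on the left nodes, and $\pi\le\pi(w^-)\le\pi'$ on the right nodes.

An arc of $N_w$ leaving a left node belongs to $N_{r'}$, and one leaving a right node belongs to $N_r$. Each of the two arcs leaving $w^-$ belongs to $N_r$ or $N_{r'}$. Every other arc that does not leave $w^+$ belongs to both. Therefore $\min(\pi,\pi')$ satisfies the potential inequality on all arcs of $N_w$ that do not leave $w^+$. As $w^+$ lies on no cycle, $N_w$ has no negative cycle.
\end{proof}

The \emph{chains} of $U(h)$ are the paths obtained by cutting it at the terminals, at the ends of $h$, and at its vertices of degree other than two.

\begin{lemma}\label{l:size}
\begin{enumerate}
\item[(a)] A reduced instance of size $\mu$ has at least $\mu/3$ short routes. If its short routes have distinct lengths, then $\omega$ takes at least $\mu/3$ distinct values on it.
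\item[(b)] Let $A$ be a path starting at a terminal, with last edge $h$ oriented away from that terminal. If $c$ short routes do not contain $A$, then $U(h)$ has $O(c+1)$ chains.
\end{enumerate}
\end{lemma}
\begin{proof}
For the counting statements we may assume that all routes have distinct lengths. Indeed, we can perturb the lengths slightly and raise $\theta$ by $1/2$ without changing which routes are short.

The \emph{part} of a route is the path formed by the edges other than $h$ that it serves. Add the parts of the short routes in order of increasing route length. If $P$ brings two new edges, then by Lemma~\ref{l:between} all vertices between them are new. So $P$ adds at most one path with new inner vertices, and it raises the cycle rank by at most one.

For (a), let $h$ be absent, and let $\gamma$ be the cycle rank of the instance. The first route creates no cycle, so at least $\gamma+1$ routes bring new edges. The length of each of them is the value of $\omega$ on its new edges. All non-terminal vertices have degree at least three, and so $\mu\le3\gamma+1$.

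For (b), all routes containing $A$ have the same part, so there are at most $c+1$ distinct parts. Their union therefore has cycle rank at most $c+1$. Each part ends at terminals or at the tail of $h$, so the union has at most three components and at most three leaves.
\end{proof}

The cycle rank of a union of two subgraphs can be much larger than the sum of their ranks. The following lemma limits this effect.

\begin{lemma}\label{l:cross}
Let $U(h_1),U(h_2),U(h_3)$ have at most $q$ chains each, and let $\sigma$ be a shortest route. After suppression, the union of these four subgraphs has size $O(q^2)$, and $U(h_1)\cup\sigma$ has size $O(q)$.
\end{lemma}
\begin{proof}
Cut all chains, and also $\sigma$, at the ends of $h_1,h_2,h_3$, and set these three edges aside. We get $O(q)$ chains, of which $O(1)$ come from $\sigma$. It suffices to show that the common inner vertices of two chains $\alpha,\beta$ from different subgraphs lie on at most four common subpaths.

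Let $\alpha$ be a chain of $U(h)$, and let $u,v$ be common inner vertices. We claim that
\begin{equation}\label{e:cross}
|\alpha[u,v]|<|\alpha|/2\ \text{ and }\ \beta[u,v]\ne\alpha[u,v]
\quad\Longrightarrow\quad |\beta[u,v]|>|\alpha[u,v]|.
\end{equation}
Some short route $P$ serves all of $\alpha$. Split $\beta[u,v]$ into edges of $P$ and \emph{bridges}, which are paths that meet $P$ only at their ends and use no edge of $P$.

Consider a bridge with an end in the interior of $\alpha$. Substituting it for the subpath of $P$ between its ends gives a route that serves it, because the bridge avoids $h$. If this route were short, that end would have degree at least three in $U(h)$. So the bridge is strictly longer than the subpath it would replace.

Now turn $\alpha$ into a circle by identifying its two ends with each other and with all vertices of $P$ outside $\alpha$. Each edge or bridge of $\beta[u,v]$ is at least as long as the distance between its ends on the circle. For bridges with an end inside $\alpha$, the inequality is strict. This proves \eqref{e:cross} if such a bridge occurs. Otherwise $\beta[u,v]$ passes through both ends of $\alpha$, and its length is at least $|\alpha|-|\alpha[u,v]|>|\alpha[u,v]|$.

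If $\alpha\subseteq\sigma$, we have $|\beta[u,v]|\ge|\alpha[u,v]|$ unconditionally. Split the interior of each of $\alpha,\beta$ at its midpoint, assigning the midpoint to the first half. Suppose $u$ and $v$ lie in the same half of $\alpha$ and in the same half of $\beta$. If $\alpha[u,v]\ne\beta[u,v]$, then each of these two paths is at least as long as the other, and one is strictly longer. This is impossible, so each of the four pairs of halves contributes at most one common subpath.
\end{proof}

\section{Covering the Routes That Leave a Block}\label{s:cover}
A \emph{block} is a path starting at a terminal, or a pair of disjoint paths starting at $x$ and $x'$. Its edges are oriented away from the terminals. A route \emph{leaves} a block if it misses one of its edges.

We consider two kinds of blocks. Each comes with a reference flow, a residual network $N$ without negative cycles, and a subgraph $K_0$. A \emph{detour} is a cycle of $N$ that contains the reversed arc of an edge of the block. We let $\Gamma$ be any cheapest detour, and $g$ any edge of the block whose reversed arc lies on $\Gamma$. If there is no detour, $U(g)$ is taken to be empty.

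Adding $\Gamma$ to the reference flow gives two paths and no further cycles. Otherwise, dropping those cycles would give a cheaper flow avoiding the arc of $g$, and hence a cheaper detour.

\subsection{Straight Blocks}
A block $A$ is \emph{straight} if it is a prefix (or, symmetrically, a suffix) of a shortest route $\sigma$. Let $f=(p,y)$ be its last edge. The reference flow is $\sigma$ oriented towards $f$, the network $N$ is its residual network, and $K_0=U(f)\cup\sigma$.

\begin{lemma}\label{l:straight}
Every short route leaving a straight block lies in $K_0\cup U(g)$. If one of these routes is not contained in $K_0$, then $\Gamma$ uses only edges of $K_0$.
\end{lemma}
\begin{proof}
Let $R$ be a short route leaving $A$, and let $e\notin K_0$ be an edge of $R$. Take a shortest route through $e$, and let $E$ be its maximal subpath containing $e$ with no inner vertex on $\sigma$. Let $u,v$ be the ends of $E$, with $u$ before $v$ on $\sigma$. Then $P_e=\sigma[x,u]\,E\,\sigma[v,x']$ is also a shortest route through $e$. As $e\notin U(f)$, the vertex $u$ is not before $y$.

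Let $N_e$ be the residual network of $P_e$ oriented towards $e$. It has no negative cycle. Let $Y$ consist of $v^+$ and the nodes of all vertices of $\sigma[y,v]\cup E$ other than $v$. The networks $N$ and $N_e$ have the same arcs outside $Y$. Since $e\notin U(f)$, Fact~\ref{f:flow} gives:
\begin{itemize}
\item[($*$)] every closed walk in $N_e$ using the reversed arc of $f$ costs more than $\theta-|P_e|$.
\end{itemize}

For a node $w\in Y$ and a node $a$ of a vertex of $A-y$, put $D(w,a)=\dist(w,y)-|\sigma[a,y]|$. Here we identify nodes with their vertices. The function $-\dist(\cdot,y)$ is a potential of $N$. So every path from $w$ to $a$ in $N$ costs at least $D(w,a)$.

On the other hand, $N_e$ contains a \emph{return path} from $w$ to $a$ that uses the reversed arc of $f$ and costs at most $D(w,a)$:
\begin{itemize}
\item If $w$ lies on $P_e$ between $y$ and $e$, follow reversed arcs. The cost is at most $-|\sigma[a,y]|$.
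\item If $w$ is an inner vertex of $\sigma[u,v]$, or $w=v^+$, go along $\sigma$ to $u$ and then follow reversed arcs. The cost is $|\sigma[u,w]|-|\sigma[a,u]|\le D(w,a)$.
\item If $w$ is an inner vertex of $E$ between $e$ and $v$, follow reversed arcs to $v^+$ and continue as above. The cost is at most $-|E[w,v]|+|\sigma[y,v]|-|\sigma[a,y]|$, which is at most $D(w,a)$ by the triangle inequality.
\end{itemize}

Orient $R$ towards $e$. This flow uses the arc of $f$ but misses the arc of some other edge of $A$. Its difference from $P_e$ therefore contains a cycle $\Gamma_R$ of $N_e$ with a reversed arc of $A$. This cycle avoids the reversed arc of $f$ and costs at most $\theta-|P_e|$.

Let $a$ be a node of $A-y$ on $\Gamma_R$. Suppose $\Gamma_R$ meets $Y$, and let $w$ be its last node in $Y$ before $a$. The arc leaving $w$ is an unreversed edge arc or the arc $v^+v^-$, and the later arcs up to $a$ belong to $N$. So this section costs at least $D(w,a)$. Replacing it by the return path contradicts ($*$). Hence $\Gamma_R$ avoids $Y$ and is a detour, which gives $|\Gamma|\le\theta-|P_e|$.

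Next, suppose $\Gamma$ meets $Y$. Let $a$ be a node of $A-y$ on $\Gamma$, and let $w$ be the first node of $Y$ after $a$. The section from $a$ to $w$ is a path of $N_e$, and the rest of $\Gamma$ costs at least $D(w,a)$. Replacing the rest by the return path again contradicts ($*$). So $\Gamma$ avoids $Y$ and is a cycle of $N_e$. Adding it to $P_e$ shows that $e\in U(g)$.

Finally, if such an edge $e$ exists, then $|\sigma|+|\Gamma|\le\theta$. So adding $\Gamma$ to $\sigma$ gives a short route that leaves $A$. If an edge of this route were outside $K_0$, the argument above would show that $\Gamma$ avoids the corresponding set $Y$. But that set contains the tails of both arcs of the edge, and $\Gamma$ uses one of these arcs.
\end{proof}

\subsection{Aligned Blocks}
Let $Z=A\cup B$, where $A$ and $B$ are disjoint paths from $x$ and $x'$ with last edges $f=(p,y)$ and $f'=(p',y')$. Put $Z^\circ=V(Z)\setminus\{y,y'\}$. The reference flow is $Z$, as a flow to $y^+$ and $y'^+$. The network $N$ is its residual network with all arcs entering $y^-$ or $y'^-$ deleted, except $y^+y^-$ and $y'^+y'^-$. We put $K_0=U(f)\cup U(f')$. The block is \emph{aligned} if the following conditions hold.
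\begin{enumerate}
\item[A.1] $N$ has no negative cycle.
\item[A.2] If $J$ is a path of $H$ from $y$ to $z\in Z^\circ$ with no inner vertex on $Z$, then $N$ has a path from $y^-$ to $z^-$ of cost at most $|J|$. The same holds for $y'$ in place of $y$.
\item[A.3] Some short route avoiding $f$ contains $Z-f-f'$. In particular, $Z\subseteq K_0$.
\end{enumerate}
No arc of $N$ enters $y^+$ or $y'^+$. The only arcs leaving $y^-$ and $y'^-$ are the reversed arcs of $f$ and $f'$.

\begin{lemma}\label{l:swap}
Let $Z$ be aligned, and let $\Pi,\Pi'$ be node-disjoint paths of $N$ that start at $y^+,y'^+$ and avoid $y^-,y'^-$. Let $z\in Z^\circ$. Suppose that $z^-$ lies on a cycle $C$ that meets $\Pi\cup\Pi'$, or that $z^-$ lies on $\Pi\cup\Pi'$ and $C$ is empty. Then $N$ has node-disjoint paths from $y^+,y'^+$ to the same two end nodes, of total cost at most $|\Pi|+|\Pi'|+|C|$, one of which uses the reversed arc of $f$ or $f'$.
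\end{lemma}
\begin{proof}
Follow $C$ from $z^-$ until it first meets $\Pi\cup\Pi'$. By symmetry, assume this happens on $\Pi$. Let $S$ be the union of $\Pi$ and the traversed part of $C$.

For $v\in S$, let $\tail(v)$ be the path in $S$ from $v$ to the end of $\Pi$. Let $\head(v)$ be the walk from $y^+$ to $v$ along $\Pi$ if $v\in\Pi$. Otherwise, let it follow $\Pi$ to the meeting node and then follow $C$. As $|C|\ge0$, we have $|\head(v)|+|\tail(v)|\le|\Pi|+|C|$. For $v\in\Pi'$, let $\head(v)$ and $\tail(v)$ be the parts of $\Pi'$ before and after $v$.

By A.1 and A.2, there is a cheapest path $T$ from $y^+$ to $z^-$ whose first arc leads to $y^-$. Indeed, any other start can be replaced, up to the first node of $Z^\circ$, at no extra cost. Define $T'$ from $y'^+$ in the same way. We may assume that $T$ and $T'$ coincide once they meet. Let $v$ and $v'$ be their first nodes in $S\cup\Pi'$, not counting the starting nodes.

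If $v\in S$, replace $\Pi$ by $T[y^+,v]\tail(v)$. This works because $|T[y^+,v]|\le|\head(v)|$. If $v'\in\Pi'$, replace $\Pi'$ by $T'[y'^+,v']\tail(v')$ for the same reason.

Otherwise $v\in\Pi'$ and $v'\in S$. Then $v\ne v'$, so $T[y^+,v]$ and $T'[y'^+,v']$ are disjoint, and we use both new paths. Since $T$ and $T'$ are cheapest,
\[
|T'|\le|\head(v)|+|T[v,z^-]|,\qquad |T|\le|\head(v')|+|T'[v',z^-]|.
\]
Adding these gives $|T[y^+,v]|+|T'[y'^+,v']|\le|\head(v)|+|\head(v')|$, as required.
\end{proof}

\begin{lemma}\label{l:aligned}
Every short route leaving an aligned block lies in $K_0\cup U(g)$. If one of these routes is not contained in $K_0$, then each path by which $\Gamma$ joins two vertices of $Z$ outside $Z$ lies wholly in $U(f)$ or wholly in $U(f')$.
\end{lemma}
\begin{proof}
Let $R$ be a short route leaving $Z$, and let $e\notin K_0$ be an edge of $R$. Oriented towards $e$, the route uses the arcs of both $f$ and $f'$. Its difference from $Z$ thus consists of cycles and two arc-disjoint paths $\Pi,\Pi'$ of $N$, all avoiding $y^-$ and $y'^-$. The two paths are node-disjoint, by the degree property of residual networks.

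By A.1, $|Z|+|\Pi|+|\Pi'|+|e|\le\theta$. If $\Pi$ or $\Pi'$ visited $Z^\circ$, Lemma~\ref{l:swap} would give $e\in K_0$. So neither contains a reversed arc of $Z$. As $R$ leaves $Z$, one of the cycles is a detour, and therefore
\[
|Z|+|\Pi|+|\Pi'|+|\Gamma|+|e|\le\theta.
\]
By Lemma~\ref{l:swap} again, $\Gamma$ does not meet $\Pi\cup\Pi'$. Adding $\Pi$, $\Pi'$ and $\Gamma$ to $Z$ gives a short route that serves $e$ without the arc of $g$. Thus $e\in U(g)$.

On this route, each of the paths mentioned in the second statement lies between a terminal and the tail of $f$, or between a terminal and the tail of $f'$. Hence it lies in $U(f)$ or in $U(f')$.
\end{proof}

\subsection{Computing a Cover}
\begin{lemma}\label{l:cover}
Consider a straight or aligned block with $b\ge1$ edges in an instance of size $\nu$, and suppose that $c$ short routes leave it. In $\Ot(\nu+b(\min(\nu,c)+b))$ time we can compute a \emph{cover}: a subgraph containing the block, these $c$ routes and, for a straight block, a shortest route extending the block. After suppression, with the vertices of the block kept, the cover has size $O(\min(\nu,c^2)+b)$.
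\end{lemma}
\begin{proof}
Compute $K_0$. For a straight block, $\sigma$ is found by one shortest path computation.

To find $g$, we use a small auxiliary graph. For a straight block it is $K_0$. For an aligned block it consists of separate copies of $U(f)$ and $U(f')$ glued only along $Z$. By Lemmas~\ref{l:size} and~\ref{l:cross}, it has size $O(\min(\nu,c)+b)$ after suppression.

For each edge of the block, one minimum-cost flow computation finds the cost of a cheapest detour through its reversed arc in the auxiliary graph. Let $g$ be the best edge. A detour in the auxiliary graph projects to a closed walk in $N$ of the same cost, so it is not cheaper than $\Gamma$.

If $K_0$ does not already contain all $c$ routes, then $\Gamma$ is present in the auxiliary graph, by Lemma~\ref{l:straight} or~\ref{l:aligned}. In that case $g$ lies on a cheapest detour of $N$. So in either case $K_0\cup U(g)$ is a cover. Its size is bounded by Lemmas~\ref{l:size}(b) and~\ref{l:cross}.
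\end{proof}

\section{Splitting an Instance Along a Spine}\label{s:split}
A \emph{spine} is a short route $P$ that is a shortest route through one of its edges $\tau$. The two components of $P-\tau$ are its \emph{arms}.

A \emph{step} at $x$ along the first edge $h$ of $P$ does two things. It emits the current instance without $h$ as a \emph{child}. Then it deletes $x$, moves this terminal to the other end of $h$, and lowers the budget by $|h|$. Steps at $x'$ are symmetric. When the terminals meet, the short routes other than $P$ have been partitioned among the children, whatever the order of the steps. Until we step along $\tau$, the remainder of $P$ is a shortest route through $\tau$ in the current instance.

We split each child further into \emph{pieces}, one for each edge at the terminal where the step was made. All routes in a piece share a prefix, or a suffix, that $P$ does not have.

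\begin{lemma}\label{l:split}
Given a reduced instance of size $\mu$ and a spine, we can compute all non-empty pieces, as reduced instances, in $\Ot(\sqrt\mu\,(\mu+\lambda))$ time. Here $\lambda$ is the number of short routes outside a largest piece.
\end{lemma}

The rest of this section proves the lemma. Put $Q=\lceil\sqrt\mu\,\rceil$.

\subsection{Phases}
Among routes of equal length, we prefer those with fewer edges outside $P$. Then $P$ is the unique best route through $\tau$.

Let $\sigma$ be a best route in the current instance. If $\tau\in\sigma$, then $\sigma=P$. Otherwise, take the maximal subpath of $P$ that contains $\tau$ and has no inner vertex on $\sigma$. Joining its ends to the terminals along $\sigma$ gives a route no worse than $P$, and hence gives $P$ itself. So $P$ and $\sigma$ share a prefix and a suffix, and the rest of $\sigma$ is a path $\rho$ with no inner vertex on $P$. We call $\rho$ the \emph{rung}.

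A \emph{phase} steps along the common prefix, then along the common suffix, and then makes one more step at each terminal. We only use phases that do not step along $\tau$. The common prefix and suffix, when non-empty, are straight blocks.

\begin{lemma}\label{l:phase}
The edges traversed in a run of consecutive phases form an aligned block in the instance at the start of the run. This remains true in every subgraph that contains the block and the routes $\sigma$ of these phases.
\end{lemma}
\begin{proof}
Let $Z=A\cup B$ be the block. The route $\sigma$ of the last phase, extended back to the terminals, is no longer than $P$. It gives A.3.

For A.2, by symmetry we consider a path $J$ from $y'$ to $z\in Z^\circ$. If $z\in B$, the reversed arcs of $B$ give a path of non-positive cost. If $z\in A$, then $z$ lies on the common prefix of some phase. Let the rung $\rho$ of that phase join $\alpha\in A$ to $\beta\in B$. Since $\sigma$ was shortest at that time,
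\[
|A[z,\alpha]|+|\rho|\le|J|+|B[\beta,y']|.
\]
Go from $y'^-$ along reversed arcs to $\beta^+$, cross $\rho$, and follow reversed arcs to $z^-$. This path costs $-|B[\beta,y']|+|\rho|-|A[z,\alpha]|\le|J|$. In both cases, the path we found also belongs to the residual network $N_\tau$ of $P$ oriented towards $\tau$.

For A.1, let $\pi$ be a potential of $N_\tau$. A cycle of $N$ that avoids $Z$ has positive cost. Any other cycle consists of reversed arcs, which belong to $N_\tau$, and \emph{passages}. A passage leads from $u^+$ to $z^-$, where $u,z\in Z^\circ$, and has no inner vertex on $Z$. It suffices to show that it costs at least $\pi(z^-)-\pi(u^+)$.

If the passage has no inner vertex on $P$, it is a path of $N_\tau$ and we are done. Otherwise, let $w$ be its first inner vertex on $P$, say on the arm of $x'$. Let $d_1$ and $d_2$ be the lengths of the passage before and after $w$. Then
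\[
\pi(w^-)\le\pi(u^+)+d_1,\qquad \pi(y'^-)\le\pi(w^-)-|P[y',w]|.
\]
There is a path $J$ as in A.2 with $|J|\le|P[y',w]|+d_2$. By the previous paragraph, $\pi(z^-)\le\pi(y'^-)+|J|$. The three inequalities sum to the claim.

Deleting edges cannot violate A.1, and the witnesses for A.2 and A.3 use only $Z$ and the rungs. This proves the last statement.
\end{proof}

\subsection{Processing a Block}
Suppose we are given a straight block, or a run of phases, with at most $2Q$ edges. We emit its children recursively.

For a single edge, we emit and reduce the child directly. Otherwise we compute a cover by Lemma~\ref{l:cover} and split the block as follows:
\begin{itemize}
\item a run of several phases is split into two runs with nearly equal numbers of phases;
\item a single phase is split into its common prefix, its common suffix and its two final edges;
\item a straight block is split in the middle.
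\end{itemize}
Each part is processed in a copy of the cover in which the steps of the earlier parts have been applied.

The cover contains all routes that leave the block, including the routes $\sigma$ of its phases. For a straight block it also contains a shortest route extending the block. So the emitted children are correct, and by Lemma~\ref{l:phase} the parts are again aligned, straight, or single edges. The recursion has depth $O(\log\mu)$.

\subsection{Choosing the Blocks}
We proceed in \emph{epochs}. At the start of an epoch we \emph{mark} the $Q$-th edge of each arm, or its last edge if the arm is shorter. The epoch consists of \emph{rounds}.

If a mark is the first remaining edge of its arm, the round steps along it and ends the epoch. Otherwise, on an arm whose mark is its $D$-th remaining edge, call the $\lfloor D/2\rfloor$-th edge the \emph{target}. Compute $U(h)$ for both targets $h$. Let $\kappa$ be a sufficiently large constant. There are two cases.

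\paragraph{Some $U(h)$ has more than $\kappa Q$ chains.}
By Lemma~\ref{l:size}(b), at least $Q$ short routes leave that arm at or before $h$. We move the mark of the arm to $h$ and end the round.

\paragraph{Both have at most $\kappa Q$ chains.}
We simulate phases, stopping when a target has been passed or when the current route $\sigma$ contains a target. In the latter case, the part of the arm up to and including that target is a straight block.

The simulation is cheap. If $\sigma$ avoids a target $h$, it lies in $U(h)$. If it contains both targets, it contains both arms up to the targets, and the best such route can be computed once for the round. So each phase needs one shortest path computation in each of the two graphs $U(h)$. They have size $O(Q)$ after suppression, with the spine vertices up to the targets kept. The total is $\Ot(\mu+Q^2)=\Ot(\mu)$.

We then process the run of phases and the straight block, if any. One arm advances just past its target, and the other arm advances no further than past its own.

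\medskip
Every round but the last halves the distance to one of the marks, up to rounding. Hence an epoch has $O(\log\mu)$ rounds.

Whenever an arm is empty between epochs, we step along $\tau$. What remains of $P$ is then a shortest route of the current instance, so we can choose its middle edge as the new $\tau$. This happens $O(\log\mu)$ times.

\subsection{The Running Time}
An epoch either advances an arm by $Q$ edges, or empties an arm, or passes a mark that has been moved. In the last case it emits children with at least $Q$ routes in total. Only one epoch emits the largest piece. So there are $O((\mu+\lambda)/Q+\log\mu)$ epochs. Apart from the recursion on blocks, they take $\Ot(\sqrt\mu\,(\mu+\lambda))$ time.

In the recursion, we charge the size of the graph given to a part to the block whose cover it is. For a top-level block, we charge it to the round. By Lemma~\ref{l:cover}, a block with $b\le2Q$ edges that is left by $c$ routes is then charged
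\[
\Ot\bigl(\min(\mu,c^2)+b\min(\mu,c)+b^2\bigr)=\Ot\bigl(\sqrt\mu\,(\min(\mu,c)+b)\bigr).
\]
Blocks at the same depth have disjoint edge sets and emit disjoint sets of routes. The one that emits the largest piece has $\min(\mu,c)\le\mu$. For the others, the values $c$ sum to at most $\lambda$. So each depth costs $\Ot(\sqrt\mu\,(\mu+\lambda))$.

Finally, we split a child into pieces by repeatedly halving the set of edges at the relevant terminal and reducing both halves. By Lemma~\ref{l:size}(a), a reduced instance with $c$ routes that arises here has size at most $\min(\mu,3c)$. The same count by depth gives $\Ot(\mu+\lambda)$ time. This proves Lemma~\ref{l:split}.

\section{Finding the $k$ Shortest Paths}\label{s:alg}
\subsection{Enumerating the Short Routes}
\begin{lemma}\label{l:enum}
There is a randomized algorithm that always outputs an implicit representation of exactly the short routes of a given instance. If the instance has size $m$ and at most $k$ short routes, all of distinct lengths, then its expected running time is $\Ot(m+k\sqrt{\min(k,m)})$.
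\end{lemma}
\begin{proof}
Reduce the instance, and stop if it is empty. Choose one of the distinct values of $\omega$ uniformly at random. Take an edge $\tau$ with this value, and let the spine be a shortest route through $\tau$. Output the spine, apply Lemma~\ref{l:split}, and recurse on the pieces. Every short route is output exactly once.

Now assume distinct lengths. By Lemma~\ref{l:size}(a), every reduced instance in the recursion has size at most $M=\min(m,3k)$. Consider one of size $\mu$. The values of $\omega$ correspond to $d\ge\mu/3$ different routes, and the spine is uniform among them.

Call a prefix or suffix \emph{popular} if more than $3d/4$ of these routes have it. The popular prefixes are nested, and so are the popular suffixes. With probability at least $1/2$, the spine has all of them. In that case every piece contains at most $3d/4$ of the $d$ routes, and $\lambda\ge d/4$. Hence $\mathbb E[\lambda]\ge\mu/24$, and the expected cost of this instance is $\Ot(\sqrt M\,\mathbb E[\lambda])$.

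A route counts towards $\lambda$ once as a spine. Otherwise it counts only when it enters a piece with at most half of the routes. So the values $\lambda$ sum to $O(k\log(k+1))$ over the whole recursion, and the time bound follows.

For the representation, every edge of a derived graph is either inherited unchanged or is a record listing at least two edges of the graph it came from. Each instance stores the prefix and suffix fixed by earlier steps as linked lists, which share their tails with those of other instances. A route is stored as these two lists, its spine and its length. Expanding the records takes time linear in the number of original edges on the route.
\end{proof}

\subsection{Finding the Threshold}
We break ties by random perturbation, in the manner of the isolation lemma \cite{MVV}. Put $\Lambda=10m(k+1)^2$. Replace each length $\ell(e)$ by $n\Lambda\,\ell(e)+r_e$, where the $r_e$ are independent and uniform in $\{1,\dots,\Lambda\}$. The new lengths are positive, and the new order of the simple paths refines the old one.

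\begin{lemma}\label{l:iso}
With probability at least $9/10$, the $k+1$ shortest simple $s$--$t$ paths have pairwise distinct new lengths.
\end{lemma}
\begin{proof}
Suppose two of them tie, and let $e$ be an edge on exactly one of the two. Then, for some $i,j\le k+1$, the $i$-th smallest length of a path containing $e$ equals the $j$-th smallest length of a path avoiding $e$. Once all other perturbations are fixed, each pair $(i,j)$ allows at most one value of $r_e$. The union bound gives probability at most $m(k+1)^2/\Lambda=1/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Perturb the lengths. Use binary search to find the largest integer $\theta$, up to the total length of all edges, for which at most $k$ routes are short. This takes $O(\log(nkW))$ tests.

To test $\theta$, run the algorithm of Lemma~\ref{l:enum} $O(\log(nkW))$ times, stopping each run after twice the stated time bound. A run that finishes reveals the exact number of short routes. If no run finishes, we answer that there are more than $k$.

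Suppose the event of Lemma~\ref{l:iso} holds. If at most $k$ routes are short, they have distinct lengths, so each run finishes with probability at least $1/2$. Thus, with constant probability, all tests are answered correctly. The search then ends with a finished run that has either exactly $k$ routes or, at the maximal threshold, all routes.

We can recognize this outcome, and it certifies the answer because finished runs are always correct. If it does not occur, we start again. The expected number of attempts is constant. Finally, we sort the routes and recover their original lengths by dividing by $n\Lambda$ and rounding down.
\end{proof}

\section{Implications}\label{s:impl}
\paragraph{Sparse Graphs}
Planar graphs, minor-free graphs and graphs of bounded degree have $m=O(n)$. For them, Theorem~\ref{t:main} gives the following bound without using separators or an embedding.

\begin{corollary}
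In an undirected graph with $O(n)$ edges, the $k$ shortest simple $s$--$t$ paths can be found, in implicit form, in $\Ot(n+k\sqrt{\min(k,n)})$ expected time.
\end{corollary}

\paragraph{Paths of Bounded Length}
To find all simple paths up to a given length, we double $k$ until the $k$-th path is too long or does not exist.

\begin{corollary}
If an undirected graph has $N$ simple $s$--$t$ paths of length at most $\theta$, they can be counted and represented implicitly in $\Ot(m+N\sqrt{\min(N,m)})$ expected time.
\end{corollary}

\paragraph{Cycles Through an Edge}
The simple cycles through an edge $st$ correspond to the simple $s$--$t$ paths in the graph without that edge. So the $k$ shortest of these cycles can be found within the bound of Theorem~\ref{t:main}.

\end{document}
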